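\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\K}{\mathcal K}
\newcommand{\wh}{\widehat}

\begin{document}
\title{Topological unlinking of ribbon 2-links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The group of a trivial link of 2-spheres in $S^4$ is freely generated by meridians. For knots, M.~Freedman proved the converse in the topological category. For links the converse is an open problem, because the disc embedding theorem is not available for non-abelian free groups. J.~Hillman showed that it holds up to $s$-concordance. We prove that it holds for ribbon 2-links with any number of components, and we classify the ribbon 2-links with free groups up to homeomorphism. More generally, if an orientable 5-dimensional 2-handlebody is homotopy equivalent to a wedge of $r$ circles, then its boundary is homeomorphic to $\#^r(S^1\times S^3)$. The main step is to push the relators of a presentation arbitrarily close to the standard ones, in the lower central series, while using only a fixed finite set of conjugating elements. A repetition among these elements then produces $\pi_1$-null capped gropes.
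\end{abstract}

\maketitle

\section{Introduction}

An $r$-component {\em 2-link} $L$ is a disjoint union of $r$ locally flat 2-spheres in $S^4$, and its {\em group} is $\pi_1(S^4\setminus L)$. We call $L$ {\em topologically trivial} if its components bound disjoint locally flat 3-balls. In this case the group is free and has a basis consisting of meridians. The {\em unlinking problem} asks whether the converse is true. For $r=1$ the answer is due to Freedman.

\begin{thm}[{\cite[Theorem 11.7A]{FQ}}]
A 2-knot with infinite cyclic group is topologically trivial.
\end{thm}

For $r\geq2$, Hillman obtained the following weaker conclusion. See also \cite{KL} for related results on closed 4-manifolds with free fundamental group.

\begin{thm}[{\cite[Corollary 14.9.1]{H}}]
A 2-link whose group is freely generated by meridians is $s$-concordant to the trivial link.
\end{thm}

Here an $s$-concordance is a concordance whose exterior is an $s$-cobordism rel boundary. One would like to know that this $s$-cobordism is a product. The 5-dimensional $s$-cobordism theorem rests on the disc embedding theorem, which is known for amenable fundamental groups \cite{FQ,FT,KQ,K2}. For the free group of rank two, a counterexample to disc embedding has been announced \cite{O}. So a solution has to use something particular to the links in question.

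A 2-link is {\em ribbon} if it is obtained from a smoothly trivial 2-link by joining components with tubes along disjoint smoothly embedded 1-handles. Examples are the spun links and the doubles of ribbon discs. We solve the unlinking problem for this class.

\begin{thm}\label{unlink}
A ribbon 2-link is topologically trivial if and only if its group is freely generated by meridians.
\end{thm}

\begin{rem}
(1)~We do not settle the problem for 2-links that are not ribbon, and we make no assertion in the smooth category.\\
(2)~A.~Kawauchi \cite{Ka} has claimed a smooth unlinking theorem for all surface-links, which contains the smooth unknotting conjecture. To our knowledge that conjecture is still generally regarded as open. We do not use \cite{Ka}.
\end{rem}

Theorem~\ref{unlink} is a consequence of a result on closed 4-manifolds. A {\em 2-handlebody} is a compact connected smooth manifold built from handles of index at most 2.

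\begin{thm}\label{main}
Let $Q$ be an orientable 5-dimensional 2-handlebody. Suppose that $\pi_1(Q)$ is free of rank $r$ and that $\chi(Q)=1-r$. Then $\partial Q$ is homeomorphic to $\#^r(S^1\times S^3)$.
\end{thm}

For $r\leq1$ this follows from the classification theorems of \cite{FQ}. The Andrews--Curtis conjecture for presentations of free groups would give a diffeomorphism for all $r$ \cite{AC}. Theorem~\ref{main} says that the topological conclusion holds regardless of that conjecture. Taking $Q=V\times[0,1]$, we get the following.

\begin{cor}
If an orientable 4-dimensional 2-handlebody $V$ is homotopy equivalent to a wedge of $r$ circles, then the double of $V$ is homeomorphic to $\#^r(S^1\times S^3)$.
\end{cor}

Theorem~\ref{main} also applies when the meridians do not form a basis.

\begin{cor}\label{classify}
Let $L$ and $L'$ be ribbon 2-links with free groups. There is a homeomorphism of $S^4$ taking $L$ to $L'$ if and only if there is an isomorphism of their groups taking meridians to meridians, up to conjugation and inversion.
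\end{cor}

The proof of Theorem~\ref{main} uses a principle that goes back to Milnor's theory of link-homotopy \cite{M}: a long commutator in few letters repeats a letter, and a repeated letter can be traded for self-intersections. Freedman and Teichner \cite{FT} and Krushkal \cite{K1} used it to find $\pi_1$-null discs in capped gropes whose double points represent few group elements. In a free group the principle usually gives nothing, because the known ways of lengthening the commutators create too many new group elements. In section~4 we show that, for the presentations coming from Theorem~\ref{main}, Andrews--Curtis moves make the commutators arbitrarily long while the set of group elements stays fixed (Theorem~\ref{deep}). In section~5 we turn such a presentation into a homeomorphism (Theorem~\ref{surgery}).

\section{Capped gropes}

We recall what we need from \cite[Chapter 2]{FQ} and \cite[sections 1 and 2]{KQ}.

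\begin{defi}
A {\em capped surface} is an oriented surface together with discs, called {\em caps}, attached along a symplectic basis of curves. A {\em capped grope} is obtained from a capped surface by repeatedly replacing a cap with a capped surface having one boundary component. The first surface is the {\em base}, and the union of all surfaces other than the caps is the {\em body}. The capped grope is {\em disc-like} or {\em sphere-like} according as the base has one or no boundary component. A {\em branch} is the pair of subgropes attached to two dual curves on the base. It is {\em dyadic} if all its surfaces other than caps have genus one.

A capped grope has {\em height 2} if it is obtained from a capped surface by replacing each cap once. A cap has class 1, and a capped grope has {\em class} $\geq k$ if in each branch the classes of the two subgropes add up to at least $k$.
\end{defi}

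Capped gropes in 4-manifolds are always framed, that is, they come with an immersion of the product of $[-1,1]$ and a regular neighborhood of the standard model in $\mathbb R^3$. An embedded capped grope therefore has arbitrarily many disjoint parallel copies. A union of capped gropes is {\em properly immersed} if its only singularities are transverse double points between caps. We write $\nu X$ for a regular neighborhood of $X$.

\begin{lem}[{\cite[section 2.3]{FQ}, \cite[section 1.2]{KQ}}]\label{twocaps}
Let $\Sigma$ be the base of an embedded capped surface with dual pairs of caps $U_\iota,V_\iota$. The surface obtained from $\Sigma$ by surgery along all the $U_\iota$ is isotopic, in a neighborhood of the capped surface, to the one obtained by surgery along all the $V_\iota$.
\end{lem}

This is a statement about the model, so it holds for topological embeddings of the thickened model as well.

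We use the following operations from \cite[sections 2.1--2.3]{KQ}. They take place in a small neighborhood of the capped grope and preserve framings.
\begin{itemize}
\item {\em Contraction across a cap} $C$ of a dyadic branch removes the branch and inserts parallel copies of $C$ into the base.
\item {\em Splitting} divides a cap or a higher surface along an arc, and doubles the dual subgrope. It does not lower the class. Repeated splitting makes all branches dyadic.
\item If $C_1$ and $C_2$ are distinct caps of a dyadic branch, a sheet meeting $C_1$ can be {\em pushed off $C_1$ and across $C_2$}. It then misses $C_1$ and contains parallel copies of $C_2$.
\end{itemize}

Let $\HH$ be an immersed union of disc-like capped gropes in a 4-manifold $M$, with a chosen lift of each of them to the universal cover. At a double point on a sheet $C$, the lift of $C$ meets the translate of the lift of the other sheet by some $g\in\pi_1(M)$. We call $g$ the {\em label} of the point on $C$. Its label on the other sheet is $g^{-1}$.

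The next lemma is a version, with class in place of height, of the exponential contraction theorem of \cite{FT}. The argument is Krushkal's.

\begin{lem}[cf. {\cite[Theorem 3]{K1}}]\label{pigeon}
Suppose that $\pi_1(M)$ is torsion free, that $\HH$ is properly immersed of class $\geq k$, and that fewer than $k$ labels occur. Then the boundary circles of $\HH$ bound framed immersed discs in $\nu\HH$ all of whose intersections and self-intersections have label $1$.
\end{lem}

\begin{proof}
Parallel copies of a sheet have the same labels as the sheet. So by splitting we can arrange the following.
\begin{itemize}
\item[$(*)$] Every branch is dyadic and has at least $k$ caps. At most one non-trivial label occurs on each cap. Double points involve only caps and bases, and those involving a base have label 1.
\end{itemize}
It suffices to remove one branch while preserving $(*)$ and creating no new non-trivial label.

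If some cap of the branch has no non-trivial label, we contract across it. Otherwise two caps $C_1,C_2$ carry the same label $g\neq1$. Split $C_1$ so as to separate its points of label 1 from those of label $g$, and split the surfaces below it. This replaces the branch by two dyadic branches. One of them has a cap with no non-trivial label, and we contract across that cap. Do the same for $C_2$ in the remaining branch. We are left with one branch, in which all double points on $C_1$ and $C_2$ have label $g$.

Discard the other caps of this branch. Since $g\neq g^{-1}$, all sheets meeting $C_1\cup C_2$ now belong to caps of other branches. Push the sheets meeting $C_1$ off $C_1$ and across $C_2$. They acquire intersections with the sheets meeting $C_2$, and these have label $g^{-1}g=1$. Finally contract across $C_1$, which has no double points left.
\end{proof}

We use Freedman's disc theorem in the following form. It is the case of the trivial group in a theorem of Cha and Powell, and it has no hypothesis on the fundamental group of the ambient manifold.

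\begin{thm}[{\cite[Theorem 3.4]{CP}}]\label{disc}
Let $E$ be a compact oriented smooth 4-manifold, and let $\K\subset E$ be a properly immersed union of disc-like capped gropes of height 2 with boundary in $\partial E$. Let $K_1$ be the union of the bases. If every loop in $\nu\K\setminus K_1$ is null-homotopic in $E\setminus K_1$, then there are disjoint flat embedded discs in $E$ with the same framed boundary as $\K$.
\end{thm}

\section{Nilpotent completions}

We write $\gamma_k\Phi$ for the lower central series of a group $\Phi$, with $\gamma_1\Phi=\Phi$. If $\Phi$ is free of finite rank $n$, we call
\[\wh\Phi=\varprojlim\Phi/\gamma_k\Phi\]
a {\em complete free group of rank $n$}. It has the inverse limit topology, and homomorphisms between such groups are understood to be continuous. The images of the generators under a homomorphism can be prescribed freely. Any $n$ elements that give a basis of $\Phi/\gamma_2\Phi$ are the images of the generators under an automorphism of $\wh\Phi$. Hence, if $a$ elements give part of a basis of $\Phi/\gamma_2\Phi$, the quotient of $\wh\Phi$ by their closed normal closure is complete free of rank $n-a$.

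We need three standard facts about a finitely generated nilpotent group $G$ \cite{LR,HMR}.
\begin{itemize}
\item[(N1)] The {\em isolator} of a subgroup $I$, which is the set of elements having a positive power in $I$, is a subgroup containing $I$ with finite index. A subgroup equal to its isolator is called {\em isolated}.
\item[(N2)] A subgroup mapping onto $H_1(G)$ is $G$. A subgroup whose image has finite index in $H_1(G)$ has finite index in $G$.
\item[(N3)] $G$ acts nilpotently on the integral cohomology groups of each of its normal subgroups.
\end{itemize}

\begin{lem}\label{H2}
Let $J$ be an isolated subgroup of $\Phi/\gamma_k\Phi$, and for $l\geq k$ let $J^{(l)}$ be its preimage in $\Phi/\gamma_l\Phi$. Then $\varinjlim_l H^2(J^{(l)};\Z)=0$.
\end{lem}

\begin{proof}
There is a chain $\Phi/\gamma_k\Phi=G_0\supset G_1\supset\dots\supset G_s=J$ in which $G_{i+1}$ is the kernel of an epimorphism $G_i\to\Z$. Indeed, if $J\subsetneq G_i$, then $J$ has infinite index in $G_i$, so by (N2) it lies in such a kernel. The process stops because the Hirsch length drops.

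We show by induction that $\varinjlim_l H^2(G_i^{(l)};\Z)=0$. A central extension of $\Phi/\gamma_l\Phi$ has trivial $\gamma_{l+1}$, so its pull-back to $\Phi/\gamma_{l+1}\Phi$ splits. This is the case $i=0$. Let $t$ generate $G_i/G_{i+1}$. The Wang sequences
\[H^2(G_i^{(l)};\Z)\longrightarrow H^2(G_{i+1}^{(l)};\Z)\xrightarrow{\ t-1\ }H^2(G_{i+1}^{(l)};\Z)\]
are exact and natural in $l$. So the assertion for $i$ implies that $t-1$ is injective on $\varinjlim_l H^2(G_{i+1}^{(l)};\Z)$. By (N3), each element of this group is killed by a power of $t-1$. Hence the group is zero.
\end{proof}

The following proposition is an analogue of the fact that subgroups of free groups are free. The image of $\beta$ itself need not be complete free, so we enlarge it.

\begin{prop}\label{factor}
Let $\beta:E\to V$ be a homomorphism of complete free groups. If $\beta$ is not injective, then it factors through a complete free group of rank smaller than that of $E$.
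\end{prop}

\begin{proof}
Let $m$ be the rank of $E$ and write $V=\wh\Phi$. Let $I_k$ be the image of $E$ in $\Phi/\gamma_k\Phi$, and let $J_k$ be its isolator. The images of the groups $J_l$ $(l\geq k)$ in $J_k$ decrease with $l$ and contain $I_k$. By (N1) they stabilize, say at $D_k$. The maps $D_{k+1}\to D_k$ are onto, and the towers $(D_k)$ and $(J_k)$ map into each other compatibly. Since $J_l\subset J_k^{(l)}$, Lemma~\ref{H2} gives
\begin{equation}\label{vanish}
\varinjlim H^2(D_k;\Z)=\varinjlim H^2(J_k;\Z)=0.
\end{equation}
The image of $\beta$ lies in $D=\varprojlim D_k\subset V$.

The rank of $H_1(D_k)$ is non-decreasing in $k$. It is at most $m$, since $I_k$ has finite index in $D_k$. So it has a constant value $m'\leq m$ for $k\geq k_0$. For $l\geq k\geq k_0$ the epimorphism $H_1(D_l)\to H_1(D_k)$ has finite kernel, and therefore
\[\mathrm{Ext}(H_1(D_k),\Z)\longrightarrow\mathrm{Ext}(H_1(D_l),\Z)\]
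is injective. These groups embed naturally in $H^2$, so they vanish by \eqref{vanish}. Thus $H_1(D_l)\cong H_1(D_k)\cong\Z^{m'}$.

Choose $h_1,\dots,h_{m'}\in D$ giving a basis of this group. They generate each $D_k$ by (N2). Let $\Psi$ be free on $e_1,\dots,e_{m'}$, and define $\beta':\wh\Psi\to D$ by $e_u\mapsto h_u$. As in Stallings' theorem \cite{S1}, we claim that for each $c\geq 2$ there are $k\geq k_0$ and a homomorphism
\[\sigma_c:D_k\longrightarrow\Psi/\gamma_c\Psi,\qquad\sigma_c(h_u)=e_u\quad(u=1,\dots,m').\]
For $c=2$ take the abelianization. The obstruction to lifting $\sigma_c$ to $\Psi/\gamma_{c+1}\Psi$ lies in $H^2(D_k;\gamma_c\Psi/\gamma_{c+1}\Psi)$. The coefficient group is free abelian of finite rank, so by \eqref{vanish} the obstruction vanishes after increasing $k$. Multiplying a lift by a homomorphism $H_1(D_k)\to\gamma_c\Psi/\gamma_{c+1}\Psi$, we can make it send each $h_u$ to $e_u$. This proves the claim.

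Since the $h_u$ generate each $D_k$, the maps $\sigma_c$ are compatible. They define $\sigma:D\to\wh\Psi$ with $\beta'\sigma=\mathrm{id}_D$. Hence $\beta=\beta'\psi$, where $\psi=\sigma\beta$.

It remains to exclude $m'=m$. The map $\Z^m\to\Z^{m'}$ induced by $\psi$ modulo $\gamma_2$ has finite cokernel. If $m'=m$, it is a rational isomorphism. The graded Lie ring of a free group is a free Lie ring, in particular torsion free, so $\psi$ is then injective on every quotient $\gamma_c/\gamma_{c+1}$. Thus $\psi=\sigma\beta$ is injective, and so is $\beta$, contrary to the hypothesis.
\end{proof}

\section{Presentations of free groups}

Let $F$ be the free group on $x_1,\dots,x_r$, with word length $|g|$, and let $Z$ be the free group on $z_1,\dots,z_n$. The kernel $N$ of the projection $F*Z\to F$ is free on the {\em translates} ${}^gz_j=gz_jg^{-1}$ $(g\in F)$. Let $N_d$ be the subgroup generated by the ${}^gz_j$ with $|g|\leq d$. Then $N_0=Z$ and ${}^gN_d\subset N_{d+|g|}$. The number $r$ is fixed, but $n$ will vary.

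\begin{defi}
A {\em presentation} is an $n$-tuple $P=(R_1,\dots,R_n)$ of elements of $N$, called {\em relators}. It has {\em range $\leq d$} if\\
(1)~each $R_j$ lies in $N_d$, and\\
(2)~each $z_j$ is a product of conjugates, by elements of $N_d$, of elements $({}^gR_i)^{\pm1}$ with $|g|\leq d$.
\end{defi}

So $P$ has finite range if and only if its relators normally generate $N$ in $F*Z$. The range puts no bound on the lengths of the words involved.

We consider renumbering of relators and the following Andrews--Curtis moves.
\begin{itemize}
\item[(A1)] Add a generator $z_{n+1}$ and a relator $z_{n+1}w$, where $w\in N$ involves only the old generators.
\item[(A2)] Replace $R_j$ by $({}^gR_j)^{\pm1}$, where $g\in F$.
\item[(A3)] Replace $R_j$ by $R_jw$, where $w$ lies in the normal closure in $N$ of the translates of the other relators.
\end{itemize}

The aim of this section is the following theorem. Its point is that $d$ does not depend on $k$.

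\begin{thm}\label{deep}
Let $P$ be a presentation of finite range. Then there is an integer $d$ such that, for every $k$, the moves (A1)--(A3) transform $P$ into a presentation $(R_1,\dots,R_n)$ of range $\leq d$ with $R_j\in z_j\,\gamma_kN_d$ for all $j$.
\end{thm}

Since $N_d$ is a free factor of $N_{d+1}$, we can form the union $\wh N=\bigcup_d\wh N_d$, on which $F$ acts by translation. A {\em formal presentation} is an $n$-tuple in $\wh N$. The {\em formal moves} are (A1)--(A3) with $w\in\wh N$, where in (A3) we require $w$ to lie in the closed normal closure, in some $\wh N_d$, of finitely many translates of the other relators.

The exponent sums of the generators $z_i$, counted together with their translates, in the relators $R_j$ form the {\em exponent matrix}. For a presentation of finite range it lies in $GL_n(\Z)$, and formal moves preserve this property. We only consider formal presentations that have it.

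\begin{defi}
A {\em linear presentation} is a formal presentation in which each relator is specified to be either {\em local}, meaning an element of $\wh Z$, or an {\em $x_i$-relator} for some $i$, meaning an expression $a\,({}^{x_i}b)^{-1}$ with $a,b\in\wh Z$. The number of relators that are not local is the {\em complexity}.

Let $V$ be the quotient of $\wh Z$ by the closed normal closure of the local relators. As the exponent matrix is invertible, $V$ is complete free and its rank is the complexity. Let $E_i$ be the complete free group with one generator for each $x_i$-relator $a\,({}^{x_i}b)^{-1}$, and let
\[\alpha_i,\ \beta_i:E_i\longrightarrow V\]
send this generator to $a$ and to $b$ respectively. A closed normal subgroup $U\subset V$ is {\em balanced} if $\alpha_i^{-1}(U)=\beta_i^{-1}(U)$ for all $i$. The linear presentation is {\em tight} if $V$ is the only balanced subgroup.
\end{defi}

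The first lemma is a form of Higman's linearization trick \cite{Hi}.

\begin{lem}\label{linear}
The moves (A1)--(A3) transform any presentation of finite range into a tight linear presentation.
\end{lem}

\begin{proof}
Suppose that the relators lie in $N_d$, and put $z_{j,1}=z_j$. Run through the reduced words $g=x_i^{\varepsilon}h$ $(\varepsilon=\pm1)$ with $1\leq|g|\leq d$ in order of length. For each $j$, add a generator $z_{j,g}$ and the relator $z_{j,g}\,({}^{x_i^{\varepsilon}}z_{j,h})^{-1}$. This is an $x_i$-relator, after a move (A2) if $\varepsilon=-1$. Modulo the new relators we have ${}^gz_j=z_{j,g}$. So moves (A3) make all the old relators local. The resulting relators still normally generate $N$.

Let $U$ be balanced. Then $\alpha_i$ and $\beta_i$ induce two embeddings of the same quotient of $E_i$ into $V/U$. Hence $V/U$ embeds in the HNN extension
\[\Gamma=\langle\, V/U,\ x_1,\dots,x_r\mid x_i\beta_i(e)x_i^{-1}=\alpha_i(e)\ \ (e\in E_i,\ 1\leq i\leq r)\,\rangle\]
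\cite[Chapter IV]{LS}. The natural homomorphism $F*Z\to\Gamma$ kills all relators, so it kills $Z$. Thus $U$ contains the image of $Z$, which is dense in $V$. Therefore $U=V$.
\end{proof}

The reduction in the next lemma is in the spirit of Stallings' folding \cite{S2}, and of the filtrations used to show that Nil groups of regular rings vanish \cite{W}.

\begin{lem}\label{fold}
Formal moves transform a tight linear presentation of positive complexity into a tight linear presentation of smaller complexity.
\end{lem}

\begin{proof}
Since $V\neq1$, the trivial subgroup is not balanced. So some $\alpha_i$ or $\beta_i$ is not injective. The two cases are interchanged by (A2) and the substitution of $x_i^{-1}$ for $x_i$, so we treat the second. By Proposition~\ref{factor}, $\beta_i$ is a composition
\[E_i\xrightarrow{\ \psi\ }E'\xrightarrow{\ \beta'\ }V,\]
where $E'$ is complete free on $e_1,\dots,e_{m'}$ and $m'$ is smaller than the rank $m$ of $E_i$. Let $a_s({}^{x_i}b_s)^{-1}$ $(s=1,\dots,m)$ be the $x_i$-relators, and let $\psi_s(e_1,\dots,e_{m'})$ be the image of the $s$th generator under $\psi$. Choose lifts $b'_u\in\wh Z$ of the elements $\beta'(e_u)$.

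By (A1), add generators $t_u$ and $x_i$-relators $t_u({}^{x_i}b'_u)^{-1}$ $(u=1,\dots,m')$. Modulo the closed normal closure in $\wh N_1$ of these relators and of the $x_i$-translates of the local relators, we have
\[{}^{x_i}b_s\equiv\psi_s({}^{x_i}b'_1,\dots,{}^{x_i}b'_{m'})\equiv\psi_s(t_1,\dots,t_{m'}).\]
So moves (A3) replace the $m$ old $x_i$-relators by the local relators
\[a_s\,\psi_s(t_1,\dots,t_{m'})^{-1}.\]
The complexity has dropped by $m-m'$.

We check that the new presentation is tight. Denote its data by $V'$, $\alpha'_l$, $\beta'_l$, and let $\varphi:V\to V'$ be the natural map. For $l\neq i$ we have $\alpha'_l=\varphi\alpha_l$ and $\beta'_l=\varphi\beta_l$. Moreover
\[\alpha'_i(e_u)=t_u,\qquad\beta'_i=\varphi\beta',\qquad\alpha'_i\psi=\varphi\alpha_i,\qquad\beta'_i\psi=\varphi\beta_i .\]
Let $U'\subset V'$ be balanced. By these equations $\varphi^{-1}(U')$ is balanced, so $\varphi(V)\subset U'$. Then $U'$ contains the image of $\beta'_i$, and being balanced it contains the image of $\alpha'_i$. Thus $U'$ contains all the old generators and all the $t_u$. Hence $U'=V'$.
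\end{proof}

\begin{prop}\label{formal}
A finite sequence of formal moves transforms any presentation of finite range into $(z_1,\dots,z_n)$ for some $n$.
\end{prop}

\begin{proof}
By Lemmas~\ref{linear} and \ref{fold}, we may assume that all relators are local. By row operations we may assume that the exponent matrix is the identity. The quotient of $\wh Z$ by the closed normal closure of the $R_i$ with $i\neq j$ is complete free of rank one, so it is $\Z$. In this quotient $R_j$ equals $z_j$. So one move (A3) replaces $R_j$ by $z_j$. Do this for $j=1,\dots,n$ in turn.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{deep}]
Let $P=P^0,P^1,\dots,P^s=(z_1,\dots,z_n)$ be a sequence given by Proposition~\ref{formal}. We construct integers $d_i$, independent of $k$, and presentations $P^i_k$ of range $\leq d_i$, obtained from $P$ by ordinary moves, such that $P^i_k$ and $P^i$ have the same image in $N_{d_i}/\gamma_kN_{d_i}$. The case $i=s$ is the theorem. Put $P^0_k=P$.

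Given $d_i$, choose $e\geq d_i$ so that the formal move from $P^i$ to $P^{i+1}$ takes place in $\wh N_e$ and uses only translations of length $\leq e$. Modulo $\gamma_k$, the element $w$ of this move equals an element of $N_e$ in case (A1). In case (A3) it equals a finite product of $N_e$-conjugates of translates of the other relators and their inverses. Use this finite expression, with the relators of $P^i_k$ in place of those of $P^i$, to perform an ordinary move on $P^i_k$. In case (A2), perform the same move. Call the result $P^{i+1}_k$. Its relators lie in $N_{2e}$ and agree with those of $P^{i+1}$ modulo $\gamma_k$.

Each old relator is a product of $N_e$-conjugates of translates, by elements of length $\leq e$, of the new relators and their inverses. In case (A1), the new generator is the product of the new relator and an element of $N_e$. Substituting these expressions into condition (2) for $P^i_k$, we see that $P^{i+1}_k$ has range $\leq2e$. So we can take $d_{i+1}=2e$.
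\end{proof}

\section{Surgery along relators}

Let $P$ be a presentation of finite range. Take the orientable 5-dimensional handlebody with one 0-handle and 1-handles $x_1,\dots,x_r,z_1,\dots,z_n$, and attach 2-handles along the relators. Let $W(P)$ be the boundary. It is the result of surgery on $\#^{r+n}(S^1\times S^3)$ along circles representing $R_1,\dots,R_n$.

\begin{lem}[cf. \cite{AC}]\label{AC}
The diffeomorphism type of $W(P)$ depends only on $P$, and it is unchanged by the moves (A1)--(A3).
\end{lem}

\begin{proof}
Homotopic systems of disjoint circles in a 4-manifold are isotopic, and each circle has two framings. Twisting the 1-handle $z_i$ by the generator of $\pi_1(SO(4))$ changes the framing of $R_j$ by the exponent sum of $z_i$ in $R_j$ modulo 2. The exponent matrix is invertible, so all choices of framings are equivalent. The move (A1) introduces a cancelling pair of handles, (A2) changes nothing, and (A3) is a sequence of handle slides.
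\end{proof}

\begin{thm}\label{surgery}
Let $r\geq1$, and let $k$ be larger than the number of elements of $F$ of length less than $30(d+1)$. If $P=(R_1,\dots,R_n)$ has range $\leq d$ and $R_j\in z_j\,\gamma_kN_d$ for all $j$, then $W(P)$ is homeomorphic to $\#^r(S^1\times S^3)$.
\end{thm}

\begin{proof}
Put $W_0=\#^r(S^1\times S^3)$. Let $p$ be the map from $W_0$ to a wedge of $r$ circles of length 1 which sends collars of the $r$ spheres $\{\mathrm{pt}\}\times S^3$ onto the circles, and the rest to the vertex. In the part sent to the vertex, take a small ball containing the base point and a trivial 2-link $B=B_1\cup\dots\cup B_n$. Then $\pi_1(W_0\setminus B)=F*Z$, where $z_j$ is a meridian of $B_j$, and surgery on $B$ gives $\#^{r+n}(S^1\times S^3)$.

We divide the proof into five steps.

\medskip
{\bf Step 1}: {\em Represent the relators by boundaries of embedded capped gropes.}

Write
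\[R_j=z_j\prod_\iota[u_\iota,v_\iota],\qquad v_\iota=[w_{\iota,1},[w_{\iota,2},\dots,[w_{\iota,k-2},w_{\iota,k-1}]\dots]],\]
where the $u_\iota$ and $w_{\iota,i}$ are non-empty words, not necessarily reduced, in the generators of $N_d$. We take the product to be non-empty, and use different indices $\iota$ for different $j$.

For each occurrence of a letter $({}^gz_l)^{\pm1}$ in these words, and for the first letter $z_j$, take a small normal disc of $B_l$. Drag a thin finger from its boundary to the base point along the reduced path $g$, so that the boundary represents the letter. By general position these discs can be taken disjoint. Products are realized by boundary connected sum. The commutator of the boundaries of two discs, or of two disc-like capped gropes, is realized by attaching a thin annulus along each boundary, following the framing, and plumbing the two annuli.

We obtain disjoint embedded disc-like capped gropes of class $\geq k$ in $W_0$, whose boundaries represent $R_1,\dots,R_n$ in $\pi_1(W_0\setminus B)$. Let $M$ be the result of surgery on $W_0$ along these framed boundaries. The framings extend over embedded discs, so $M\cong W_0\,\#\,n(S^2\times S^2)$. In particular $M$ is spin and $\pi_1(M)=F$.

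Let $A=A_1\cup\dots\cup A_n$ be the belt spheres of the surgery. They are disjoint from $B$. Writing $M_X$ for the result of surgery on a system $X$ of framed spheres, we have
\begin{equation}\label{ends}
M_A\cong W_0,\qquad M_B\cong W(P).
\end{equation}
The surgery discs close up our capped gropes to disjoint embedded sphere-like capped gropes $\G_1,\dots,\G_n\subset M$. The base $\Sigma_j$ of $\G_j$ meets $A\cup B$ in one point of $A_j$ and one point of $B_j$. The rest of the body misses $A\cup B$. Each cap misses $A$ and meets $B$.

Put $\G=\bigcup\G_j$ and $\Sigma=\bigcup\Sigma_j$. We also write $u_\iota,v_\iota$ for the symplectic basis of curves on $\Sigma$. Let $U_\iota$ be the cap attached to $u_\iota$, and put $U=\bigcup U_\iota$.

\medskip
{\bf Step 2}: {\em Find transverse spheres for $B$ of bounded size.}

The map $p$ lifts to a map from the universal cover of $W_0$ to the Cayley tree of $F$. We say that a complex with a chosen lift has {\em radius $<e$} if the lift lies over the open ball of radius $e$ about $1\in F$. Put $\delta=d+1$. The disc-like capped gropes of Step~1, lifted at the base point, have radius $<\delta$. Balls in a tree are contractible. So we can extend $p$ over the glued-in copies of $D^2\times S^2$, obtaining a map on $M$, in such a way that they too have radius $<\delta$. Then each wedge $\G_j\vee A_j\vee B_j$, joined at the intersection points on $\Sigma_j$, has radius $<\delta$.

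We will use the following estimate. Suppose that a complex of radius $<e$ is modified at some of its intersection points with complexes of radius $<e'$, each time by adding a piece lying close to the complex that it meets. Then the result has radius $<e+2e'$. This does not depend on the number of intersection points.

We claim that for each $l$ there is a framed immersed sphere $B_l^t\subset M$ of radius $<4\delta$ which misses $\G$ and meets $B$ in exactly one point, lying on $B_l$.

Consider the part of the universal cover of $W_0$ over the open ball of radius $2d+1$, with the lifts of $B$ removed. Its fundamental group is $N_{2d}$. By condition (2) in the definition of range, it contains a singular planar surface bounded by a meridian of $B_l$ and by copies of the lifted circles ${}^gR_i$ with $|g|\leq d$. By general position its interior misses the lifts of the surgery circles. Adding the meridian disc and copies of the surgery discs, we get an immersed sphere in $M$ of radius $<2\delta$ which meets $B$ once.

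Push the intersections of this sphere with $\G$ down to $\Sigma$, along arcs avoiding $B$ \cite[section 2.5]{FQ}. Remove them by tubing into parallel copies of $A$. Since $A\cap B=\emptyset$, no intersections with $B$ are created. The radius is now $<4\delta$. As $M$ is spin, the normal Euler number is even, and we make it zero by adding local cusps. This proves the claim.

\medskip
{\bf Step 3}: {\em Attach $\pi_1$-null capped gropes of height 2 to the curves $v_\iota$.}

Contract the subgrope of $\G$ attached to $v_\iota$ to a framed embedded disc $V^0_\iota$. Then $\Sigma_l$, with the caps $U_\iota$ and $V_\iota^0$, is an embedded capped surface, which we call $\G^0_l$. All its caps meet $B$.

Suppose that a disc meets $B_l$ at a point $q$. Take a new parallel copy of $\G^0_l$ or of $\G_l$, whose base meets $B_l$ at a point $q'$. Join the disc to this base by a tube along an arc in $B_l$ from $q$ to $q'$. This removes both intersection points. We choose all such arcs disjoint from one another and from the other points where our surfaces meet $B$. We take the copies so close to $\G$, and the tubes so thin, that they miss the spheres $B^t_l$. We apply this operation in three rounds, and then finish with a fourth.
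\begin{enumerate}
\item Remove all points of $V^0_\iota\cap B$ using copies of the $\G^0_l$. This turns each $V^0_\iota$ into a capped surface. Let $K_1$ be the union of the bases.
\item Remove all intersections of the new caps with $B$ using further copies of the $\G^0_l$. This gives embedded capped gropes of height 2. Let $K$ be the union of their bodies.
\item Remove all intersections of their caps with $B$ using copies of the $\G_l$. This replaces each of these caps by an embedded capped grope of class $\geq k$.
\item Remove the remaining intersections with $B$, which lie on the top caps, by tubing along $B$ into parallel copies of the spheres $B^t_l$.
\end{enumerate}
The result consists of $K$ and a properly immersed union $\HH$ of disc-like capped gropes of class $\geq k$, attached to $K$ in place of caps. It misses $B$, and it meets $\Sigma\cup U$ only along the curves $v_\iota$.

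Lift it so as to extend the lifts of the $v_\iota$. Its radius is $<\delta$ at the start, $<7\delta$ after three rounds, and $<15\delta$ after the fourth. Hence all labels of $\HH$ have length $<30\delta$, and there are fewer than $k$ of them. By Lemma~\ref{pigeon} we can replace $\HH$ by framed immersed discs in $\nu\HH$ whose double points all have label 1.

With these discs as caps, $K$ becomes a properly immersed union $\K$ of capped gropes of height 2 in
\[E=M\setminus\mathrm{int}\,\nu(B\cup\Sigma\cup U).\]
It has the same framed boundary as the discs $V_\iota^0$. Since all labels are 1, the subset $\nu\K\subset M$ lifts to the universal cover. So every loop in $\nu\K$ is null-homotopic in $M$.

\medskip
{\bf Step 4}: {\em The map $\pi_1(E\setminus K_1)\to\pi_1(M)$ is injective.}

By general position the kernel is normally generated by meridians of the components of $B$, $K_1$, $\Sigma$ and $U$. We show in this order that they are trivial in the complement of $B\cup K_1\cup\Sigma\cup U$.

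The sphere $B^t_l$ meets this union in one point of $B_l$. So the meridians of $B$ are trivial.

Take the normal circle bundle of $\Sigma$ over a curve parallel to $u_\iota$, and surger this torus along two parallel copies of $U_\iota$. We do this so close to $\Sigma\cup U$ that only a collar of $K_1$ is seen. We get the standard transverse sphere for the component of $K_1$ attached to $v_\iota$ \cite[section 1.4]{KQ}. It meets $K_1$ once, it misses $\Sigma\cup U$, and its other intersections are with $B$. So the meridians of $K_1$ are trivial.

The sphere $A_j$ meets $\Sigma_j$ once, and its other intersections are with $K_1$. So the meridians of $\Sigma$ are trivial.

The normal circle bundle of $\Sigma$ over a curve parallel to $v_\iota$ is a torus meeting the union in a single point, which lies on $U_\iota$. So a meridian of $U_\iota$ is the commutator of some element with a meridian of $\Sigma$, and it is trivial too.

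\medskip
{\bf Step 5}: {\em Compare the two surgeries.}

By Steps~3 and 4, Theorem~\ref{disc} applies to $\K\subset E$. It gives disjoint flat discs $V_\iota$ with the framed boundaries of the $V_\iota^0$. Then $\Sigma$, with the caps $U_\iota$ and $V_\iota$, is a topologically embedded union of framed capped surfaces, and the $V_\iota$ miss $B$.

Let $T^U$ and $T^V$ be the systems of framed spheres obtained from $\Sigma$ by surgery along the $U_\iota$ and along the $V_\iota$. They are isotopic by Lemma~\ref{twocaps}. The $j$th sphere of $T^U$ meets $A$ in a single point, on $A_j$. The $j$th sphere of $T^V$ meets $B$ in a single point, on $B_j$. Two framed embedded spheres meeting transversely in one point span a summand $S^2\times S^2$, and surgery on either of them removes this summand. Together with \eqref{ends}, this gives homeomorphisms
\[W(P)\cong M_B\cong M_{T^V}\cong M_{T^U}\cong M_A\cong W_0.\qedhere\]
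\end{proof}

\section{Ribbon 2-links with free groups}

We now combine Theorems~\ref{deep} and \ref{surgery}.

\begin{proof}[Proof of Theorem~\ref{main}]
If $r=0$, then $\partial Q$ is a homotopy 4-sphere, and Freedman's theorem applies \cite{FQ}. Let $r\geq1$. We may assume that $Q$ has one 0-handle. Since $\chi(Q)=1-r$, it has $r+n$ handles of index 1 and $n$ handles of index 2 for some $n$.

By Nielsen's theorem \cite[Chapter I]{LS}, the free group on the 1-handles has a basis $x_1,\dots,x_r,z_1,\dots,z_n$ such that the $x_i$ map to a basis of $\pi_1(Q)$ and the $z_j$ map to 1. This change of basis is realized by sliding 1-handles. The attaching circles of the 2-handles then form a presentation $P$ of finite range, and $\partial Q=W(P)$.

Take $d$ from Theorem~\ref{deep}, and then take $k$ as required by Theorem~\ref{surgery} for this $d$. The moves (A1)--(A3) transform $P$ into a presentation satisfying the hypotheses of Theorem~\ref{surgery}. By Lemma~\ref{AC} they do not change $W(P)$.
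\end{proof}

\begin{proof}[Proof of Corollary~\ref{classify}]
The condition is clearly necessary. Let $L$ be a ribbon 2-link with $r$ components, obtained from a trivial link of $r+n$ components by adding $n$ tubes. It bounds disjoint 3-discs in $B^5$ whose exterior $Q$ has one 0-handle, $r+n$ handles of index 1 and $n$ handles of index 2. The boundary of $Q$ is the manifold
\[M(L)=(S^4\setminus\mathrm{int}\,\nu L)\cup\bigsqcup_{i=1}^r(S^1\times D^3)\]
obtained by surgery on $L$. The group of $L$ is isomorphic to $\pi_1(M(L))\cong\pi_1(Q)$, and the cores of the copies of $S^1\times D^3$ represent the meridians. If the group is free, its rank is $r$. So $M(L)$ is homeomorphic to $\#^r(S^1\times S^3)$ by Theorem~\ref{main}. The same holds for $L'$.

Every automorphism of $F$ is induced by a diffeomorphism of $\#^r(S^1\times S^3)$. Hence there is a homeomorphism $h:M(L)\to M(L')$ inducing the given isomorphism. In a topological 4-manifold, homotopic systems of disjoint locally flat circles are ambient isotopic, and normal bundles are unique \cite[Chapters 8 and 9]{FQ}. So we may assume that $h$ takes the copies of $S^1\times D^3$ in $M(L)$ to those in $M(L')$ by bundle maps.

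The cores form a basis of $H_1(M(L');\Z/2)$. As in Lemma~\ref{AC}, we can therefore make $h$ preserve the framings, up to reflection, by composing with twists along the spheres $\{\mathrm{pt}\}\times S^3$. The restriction of $h$ to the link exteriors then extends over the copies of $D^2\times S^2$ to a homeomorphism $(S^4,L)\to(S^4,L')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{unlink}]
Apply Corollary~\ref{classify} with $L'$ the trivial link.
\end{proof}

\begin{rem}
The ribbon hypothesis was used only to know that $M(L)$ bounds an orientable 5-dimensional 2-handlebody. Theorem~\ref{unlink} and Corollary~\ref{classify} hold for all 2-links with this property, since $\chi(Q)=\chi(M(L))/2=1-r$ for any such handlebody $Q$.
\end{rem}

\begin{example}
Let $w$ and $w'$ be arbitrary words in $x_1,\dots,x_r,z_1,z_2$, and put $a=wz_1w^{-1}$ and $b=w'z_2w'^{-1}$. The Akbulut--Kirby relations $aba=bab$ and $a^{q+1}=b^q$ imply $a=b=1$ \cite{AK}. So they define a presentation $P$ of finite range for all $w$, $w'$ and $q\geq1$. For $w=w'=1$ these are well-known candidates for counterexamples to the Andrews--Curtis conjecture. For general $w$ and $w'$ the relators involve all the generators of $F$. In every case $W(P)$ is homeomorphic to $\#^r(S^1\times S^3)$.
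\end{example}

\end{document}
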